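\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,amscd}

\title[The theorem of the heart without a model]
{Toda brackets and the theorem of the heart for arbitrary triangulated categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\stHom}{\underline{Hom}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\mo}{mod}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\Gr}{\mathrm{Gr}^b}
\newcommand{\Ch}{\mathrm{Ch}^b}
\newcommand{\Ac}{\mathrm{Ac}^b}
\newcommand{\Db}{\mathbf{D}^b}
\newcommand{\Kb}{\mathbf{K}^b}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ht}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Sc}{\mathcal{S}}
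\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Kv}{K({}^v\T)}
\newcommand{\Ku}{K({}^u\T)}
\newcommand{\Kd}{K({}^d\T)}
\newcommand{\Kg}{K({}^{gr}\A)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{expl}[thm]{Example}

\begin{document}
\begin{abstract}
For any triangulated category with a bounded t-structure, we compute Neeman's
K-theory of virtual triangles. It consists of the K-theory of the heart and a
further summand, often very large, which is produced by Toda brackets. This
summand disappears if only triangles with unipotent Toda bracket are admitted.
The result is a functorial K-theory of triangulated categories which satisfies
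the theorem of the heart without any assumption on models.
\end{abstract}

\maketitle

% -----------------------------------------------------------------------------
\section{Introduction and preliminaries}

Let $\T$ be a small triangulated category with a bounded t-structure and let
$\A$ be its heart. This note is about a question from Neeman's
survey~\cite{N1} (for the second part in degree one, see Problem~56 there):

\begin{question}
Can Quillen's K-theory of $\A$ be recovered from the triangles of $\T$ by a
construction which is functorial in $\T$ and does not refer to a model of $\T$?
In particular, does the K-theory $\Kv$ of virtual triangles agree with $K(\A)$?
\end{question}

There are two theorems of the heart in the presence of a model. Neeman proved
$K(\A) \simeq K({}^w\T)$ for a space $K({}^w\T)$ which requires a model and is
not functorial in $\T$; see~\cite{N1,N2}. Barwick~\cite[Theorem 6.1]{Ba} proved
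that for a small stable $\infty$-category with a bounded t-structure, the
inclusion of the heart induces an equivalence on connective K-theory.

Neeman also defined functorial spaces $\Kd$ and $\Kv$, built from distinguished
and from virtual triangles. A third space is built from long exact sequences in
$\A$; he calls it $K(\Gr\A)$ and we will write $\Kg$. He showed that the
composite
$$ K(\A) \longrightarrow \Kd \longrightarrow \Kv \longrightarrow \Kg $$
is an equivalence, so that $K(\A)$ is a retract of both middle terms. Muro,
Tonks and Witte~\cite{MTW} studied these spaces in degree one and state that
$K_1(\A) = K_1({}^d\T) = K_1({}^v\T)$. In higher degrees we know of no
published result on them which goes beyond the retraction.

We answer both parts of the question. The answer to the second is negative. We
compute $\Kv$ in all degrees and find an extra summand. For the bounded derived
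category of any non-semisimple finite dimensional algebra it has infinite rank
already in degree one. Thus the statement of~\cite{MTW} on virtual triangles has
to be corrected; Example~\ref{expl:A2} includes an elementary verification of
this which does not use our main theorem. The answer to the first part is
positive. Closing the distinguished triangles under mapping cones gives a
functorial space $\Ku$, and we prove $K(\A) \simeq \Ku$ for every $\T$. We do not
decide whether $\Kd$ itself always agrees with $K(\A)$.

The method comes from \v S\v tov\'\i\v cek's description~\cite{S} of the exact
sequences of length six which are the homology of a triangle. He takes a
triangle apart by truncations and homotopy pull-backs, and finds that what
separates exact data from a distinguished triangle is a Toda bracket. We apply
both steps to acyclic triangles. The truncations define a t-structure on the
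homotopy category of these triangles, and the Toda bracket identifies its heart.
This homotopy category has a model even when $\T$ has none, so Barwick's theorem
applies to it.

\smallskip

For an additive category $\X$, let $\mo\X$ be the category of finitely presented
contravariant functors to abelian groups, and put $h_X = \Hom(-,X)$. By
Freyd~\cite{F}, $\mo\T$ is abelian, each $h_X$ is projective and injective in
it, and homological functors on $\T$ extend to exact functors on $\mo\T$. Call a
complex in $\T$ \emph{acyclic} if it is exact in $\mo\T$, and let $\Sc$ be the
homotopy category of acyclic complexes. These are complete resolutions, so
$$ M(C) = \Coker(h_{C^{-1}} \to h_{C^0}) $$
embeds $\Sc$ fully faithfully in the stable category of $\mo\T$, compatibly with
the shifts.

We assume that the suspension $\Sigma$ of $\T$ is an automorphism. A
\emph{triangle} will mean any sequence
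$$ X \overset{u}\longrightarrow Y \overset{v}\longrightarrow Z
\overset{w}\longrightarrow \Sigma X $$
with $vu$, $wv$ and $(\Sigma u)w$ zero. We view it as a complex $C$ with
$C^{-2} = X$, $C^{-1} = Y$, $C^0 = Z$ and $d^{i+3} = \Sigma d^i$. Thus triangles
and their morphisms are the complexes and chain maps fixed by the functor $\Phi$,
where $(\Phi C)^i = \Sigma^{-1}C^{i+3}$. The shift $C[1]$ of a distinguished
triangle is distinguished.

Let $\V$ be the category of acyclic triangles, with morphisms taken modulo
$\Phi$-invariant homotopies. It is the stable category of a Frobenius category,
whose exact sequences are the degreewise split ones. On the Hom-complex of two
triangles $\Phi$ permutes the factors freely, so $1-\Phi$ is surjective there.
Hence we have exact sequences
\begin{equation} \label{eq:les}
\Hom_\Sc(C[1],D) \to \Hom_\V(C,D) \to \Hom_\Sc(C,D)
\xrightarrow{1-\Phi} \Hom_\Sc(C,D).
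\end{equation}

\begin{defn}
A triangle is \emph{split} if it is a direct sum of shifts of triangles
$X = X \to 0 \to \Sigma X$. Following Vaknin~\cite{V}, it is \emph{virtual} if,
after adding a split triangle, each of its three maps can be replaced so as to
give a distinguished triangle. We call it \emph{almost distinguished} if it lies
in the strictly full triangulated subcategory $\U \subseteq \V$ generated by the
distinguished triangles.
\end{defn}

We will use Toda brackets in the form given to them by Heller~\cite{H}; compare
also~\cite{CF,M}.

\begin{lem}[Heller] \label{lem:heller}
There is a unique natural isomorphism $\theta\colon 1_\Sc \to \Phi$ with
$\theta_D = 1$ for all distinguished triangles $D$. It commutes with the shift.
\end{lem}

\begin{proof}
If $D$ and $D'$ are distinguished, every map $M(D) \to M(D')$ lifts to a morphism
of triangles. So $\Phi$ fixes $\Hom_\Sc(D,D')$ pointwise. Any $C \in \Sc$ has an
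isomorphism $e\colon C \to D$ to a distinguished triangle with the same
differential $d^{-1}$. Put $\theta_C = \Phi(e)^{-1}e$. The previous observation
shows that this is well defined and natural. It commutes with the shift because
$D[1]$ is distinguished.
\end{proof}

For an acyclic triangle $C = (u,v,w)$, the map $\theta_C$ is an automorphism of
$C$ in $\Sc$. It is the Toda bracket $\langle w,v,u \rangle$ in the sense
of~\cite[Definition 1]{S}. Indeed, that bracket is formed by lifting $u$ and
extending $w$ along a distinguished triangle on $v$, and these two maps are
components of $e$ and of its homotopy inverse. So $\langle w,v,u \rangle$
consists of the suspensions of the components $X \to X$ of the chain maps
representing $\theta_C$.

Call $C$ \emph{unipotent} if $\theta_C - 1$ is nilpotent in $\Sc$. By naturality
$\Phi(\varphi) = \theta_D\varphi\theta_C^{-1}$ for $\varphi\colon C \to D$, so
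morphisms of triangles commute with $\theta$. An endomorphism of a distinguished
triangle of $\Sc$ which is nilpotent on two vertices is nilpotent on the third.
Hence the unipotent triangles form a triangulated subcategory of $\V$, and it
contains $\U$.

\begin{defn}
Let $\M$ be an additive category with an automorphism $\Sigma$. A \emph{spectral
object} over $[n] = \{0 < \dots < n\}$ is a functor $(i \le j) \mapsto X(i,j) \in
\M$ with $X(i,i) = 0$, together with maps $X(j,l) \to \Sigma X(i,j)$ natural in
$i \le j \le l$. We write $X(i,j,l)$ for the triangle
$$ X(i,j) \to X(i,l) \to X(j,l) \to \Sigma X(i,j). $$
The categories $\Sp_n\M$ of spectral objects form a simplicial category. For a
class $\C$ of triangles in $\T$, let $\C_n \subseteq \Sp_n\T$ consist of the $X$
with all $X(i,j,l)$ in $\C$. We put
$$ \Ku = \Omega|\U_\bullet^\simeq|, $$
where $(-)^\simeq$ is the groupoid of isomorphisms. The space $\Kv$ is defined in
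the same way from the virtual triangles. Finally
$\Kg = \Omega|G_\bullet^\simeq|$, where $G_n$ consists of the spectral objects in
the category $\Gr\A$ of bounded graded objects whose triangles are long exact
sequences.
\end{defn}

Neeman formulates his definitions with squares $i \le i' \le j \le j'$ and
compatible maps $X(i',j') \to \Sigma X(i,j)$. These maps are the composites
through $\Sigma X(i,i')$, so the data are the same. Up to signs and a split
summand, the Mayer--Vietoris triangle of such a square is the cone of
$X(i,i',j) \to X(i,i',j')$, so it is acyclic when these two are. He also uses
sets of objects instead of groupoids, which makes no difference by the argument
of~\cite[Lemma 1.4.1]{W}.

The space $\Ku$ is defined for every small triangulated category and is
functorial for all triangle functors. A flag in $\A$ is a spectral object with
distinguished triangles. This gives a map $K(\A) \to \Ku$, and taking cohomology
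gives $\Ku \to \Kg$.

To state the result we need two abelian categories. Let
$\G \subseteq \mo\T^{\le0}$ consist of the functors vanishing on $\T^{\le-1}$.
Let $\B \subseteq \G$ consist of those of the form $\Coker h_v$, where $v$ is a
map in $\T^{\le0}$ with $H^0(v)$ an epimorphism. Write $\Aut\B$ for the category
of objects of $\B$ equipped with an automorphism, and put
$$ \widetilde K_q(\Aut\B) = \ker\bigl(K_q(\Aut\B) \to K_q(\B)\bigr), $$
where the map forgets the automorphism. For an exact category or a stable
$\infty$-category, $K$ denotes the connective K-theory spectrum. Additive
categories carry the split exact structure, and for $\T$ we then write
$K^\oplus(\T)$. We freely use the additivity, d\'evissage and localization
theorems of~\cite{Q}, the Gillet--Waldhausen theorem~\cite[1.11.7]{TT}, and the
agreement of Waldhausen K-theory with that of the associated stable
$\infty$-category~\cite[\S7]{BGT}.

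% -----------------------------------------------------------------------------
\section{The main result}

We can now state what we prove.

\begin{thm} \label{thm:main}
Let $\T$ be any small triangulated category with a bounded t-structure, and let
$\A$ be its heart.
\begin{enumerate}
\item A triangle is virtual if and only if it is acyclic. It is almost
distinguished if and only if it is acyclic and its Toda bracket is unipotent.
\item The map $K(\A) \to \Ku$ is a homotopy equivalence.
\item For all $n \ge 0$ we have
$$ K_n({}^v\T) \cong K_n(\A) \oplus \widetilde K_{n-1}(\Aut\B), $$
where the first summand is the image of the natural map.
\end{enumerate}
\end{thm}

\begin{rem}
By (2), every triangle functor between categories with bounded t-structures
induces a map between the K-theories of the hearts, compatibly with composition.
The functor need not respect the t-structures or lift to models. In particular,
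the hearts of any two bounded t-structures on a triangulated category have
equivalent K-theory.
\end{rem}

The proof will present both K-theories as cofibres of maps between K-theories of
abelian categories. Presentations of this kind by functor categories were used
for other purposes in~\cite{N3,RSW}. We begin with the categories involved. For
$X \in \T$, the map $h_{\tau^{\le-1}X} \to h_{\tau^{\le0}X}$ is injective on
$\T^{\le0}$. Its cokernel will be denoted by $g(X)$. This is an additive functor
$g\colon \T \to \G$, and it vanishes on $\T^{\le-1}$ and on $\T^{\ge1}$.

\begin{lem} \label{lem:G}
\begin{enumerate}
\item The category $\mo\T^{\le0}$ is abelian, and each of its objects has a
finite resolution by representable functors.
\item If $P$ is such a resolution of $N \in \G$, then $g(P)$ is also a resolution
of $N$. The functor $g$ induces an equivalence
$\Kb(\T^{\le0}/[\T^{\le-1}]) \to \Db(\G)$.
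\item There is an exact functor $H\colon \G \to \A$ with $Hg = H^0$. Its kernel
is $\B$, and it induces an equivalence $\G/\B \simeq \A$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Given $v$ in $\T^{\le0}$, let $C$ be a distinguished triangle with
$d^{-1} = v$. Then $\tau^{\le0}C^{-2}$ is a weak kernel of $v$, so
$\mo\T^{\le0}$ is abelian. The objects $\tau^{\le0}C^i$ for $i \le 0$ form a
resolution of $\Coker h_v$, which is finite because the t-structure is bounded.

(2) Clearly $\G$ is a Serre subcategory. The bounded complex $\tau^{\le-1}P$ is
exact in $\mo\T^{\le-1}$, hence contractible. So $P \to g(P)$ is a
quasi-isomorphism. For $X \in \T^{\le0}$ and $N \in \G$ we have
$\Hom(gX,N) = N(X)$. Thus $g$ embeds $\T^{\le0}/[\T^{\le-1}]$ fully in the
projectives of $\G$, and the second assertion follows from the first.

(3) Let $H$ be the right exact functor on $\mo\T^{\le0}$ with $H(h_X) = H^0X$. It
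preserves the exactness of the resolutions in (1), so it is exact. Its right
adjoint $A \mapsto h_A$ is fully faithful and takes values in $\G$. Hence
$H|_\G$ is a Serre quotient functor, and its kernel is $\B$ by definition.
\end{proof}

Let $\W$ be the category of acyclic triangles with $X,Y,Z \in \T^{\le0}$ and all
morphisms of triangles. Then $\W[1] \subseteq \W$ is given by the condition
$Z \in \T^{\le-1}$. For $C \in \W$ the map $H^0(v)$ is an epimorphism, because
$H^1X = 0$. Call $C \in \W$ \emph{pure} if $M(C)$ vanishes on $\T^{\le-1}$. In
this case the restriction $N(C)$ of $M(C)$ to $\T^{\le0}$ belongs to $\B$.

The next proposition is the central step. A precursor for hereditary algebras
$\Lambda$ is the description by Iyama and Oppermann~\cite{IO} of the stable
category of $\mo\Db(\Lambda)$ as a derived category.

\begin{prop} \label{prop:tstr}
\begin{enumerate}
\item Up to isomorphism, the pure triangles form the heart of a bounded
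t-structure on $\V$. The functor $C \mapsto (N(C),\theta_C)$ is an equivalence of
this heart with $\Aut\B$.
\item The category $\U$ consists of the unipotent triangles. The t-structure
restricts to $\U$, with heart the pairs $(N,a)$ such that $a-1$ is nilpotent.
\item Applying $g$ termwise gives a t-exact functor $\V \to \Db(\G)$, which is
$(N,a) \mapsto N$ on the hearts.
\end{enumerate}
\end{prop}

\begin{proof}
We first construct truncations. Let $C = (u,v,w) \in \W$, put $I = H^0Z$, and
form distinguished triangles
$$ Z' \to Z \to I \to \Sigma Z', \qquad Y' \to Y \to I \to \Sigma Y'. $$
Here $Z' = \tau^{\le-1}Z$, and $Y' \in \T^{\le0}$ because $H^0Y \to I$ is an
epimorphism. Since $\Hom(\T^{\le0},\Sigma^{-1}I) = 0$, the maps $Y' \to Y$ and
$Z' \to Z$ are kernels in the category $\T^{\le0}$. So we get a commutative
diagram
$$
\begin{CD}
X @>{u'}>> Y' @>{v'}>> Z' @>{w'}>> \Sigma X \\
@|         @VVV        @VVV        @|       \\
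X @>{u}>>  Y  @>{v}>>  Z  @>{w}>>  \Sigma X.
\end{CD}
$$
Let $C'$ be the upper row. It is a triangle, because $\Sigma^{-1}Z'$ lies in
$\T^{\le0}$, where $Y' \to Y$ and $Z' \to Z$ are monomorphisms.

For $W \in \T^{\le0}$, the group $\Hom(W,Y')$ is the preimage of $\Hom(W,Z')$ in
$\Hom(W,Y)$, and $\Hom(W,\Sigma^{-1}Z') = \Hom(W,\Sigma^{-1}Z)$. Therefore
$\Hom(W,C')$ is exact at $X$, $Y'$ and $Z'$. The fibres of $u'$, $v'$ and $w'$
all lie in $\T^{\le0}$: the map $H^0(u')$ is an epimorphism, and the targets of
$v'$ and $w'$ lie in $\T^{\le-1}$. These fibres generate the kernels of $h_{u'}$,
$h_{v'}$ and $h_{w'}$. So the exactness holds for all $W \in \T$, and $C'$ is
acyclic.

The kernel property also shows that every morphism from an object of $\W[1]$ to
$C$ factors uniquely through $C'$. Thus
\begin{equation} \label{eq:corefl}
\begin{gathered}
C \mapsto C' \text{ is right adjoint to } \W[1] \subseteq \W, \\
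\text{and } C' \to C \text{ is a monomorphism in } \W.
\end{gathered}
\end{equation}
After cancelling the identity of $X$, the cone of $C' \to C$ becomes an acyclic
triangle
$$ Y' \longrightarrow Z' \oplus Y \longrightarrow Z \longrightarrow \Sigma Y' $$
whose second map has components $Z' \to Z$ and $v$. This triangle is pure.

Every acyclic triangle lies in some $\W[m]$, and we can iterate the construction.
At each step the cohomology objects of the vertices are replaced by subobjects,
so the process reaches zero by boundedness. Hence each object of $\V$ has a
finite filtration whose factors, starting from the subobject, are shifts
$P_m[m]$ of pure triangles with $m$ decreasing.

\smallskip

Next we compute morphisms between pure triangles $C$ and $D$. Put
$M_j = M(C[j])$. For $A \in \A$ and $j \ge 0$ we have $\Hom(M_j,h_A) = 0$. For
$j = 0$ this holds because $H^0(v)$ is an epimorphism. For $j > 0$ it holds
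because $M_j$ is a quotient of $h_{C^j}$ and $C^j \in \T^{\le-1}$.

Let $Q$ be the image of $h_{D^0} \to h_{H^0D^0}$ in $\mo\T$. Purity of $D$ means
that $h_{D^0} \to M(D)$ factors through $Q$. So we have an exact sequence
$$ 0 \to R \longrightarrow Q \longrightarrow M(D) \to 0 $$
in which $R$ and $Q$ are submodules of $h_{H^0D^0}$. In the exact sequence
$$ \stHom(M_{j+1},Q) \to \stHom(M_{j+1},M(D)) \to \stHom(M_j,R) $$
both ends vanish for $j \ge 0$. Hence
\begin{equation} \label{eq:vanish}
\Hom_\Sc(C[j],D) = 0 \quad \text{for } j > 0.
\end{equation}
A map $M(C) \to M(D)$ factoring through a projective factors through $Q$, so it
is zero. As $M(C)$ is presented by objects of $\T^{\le0}$, we obtain
$$ \Hom_\Sc(C,D) = \Hom(M(C),M(D)) = \Hom_\B(N(C),N(D)). $$
By~\eqref{eq:les}, $\Hom_\V(C[j],D) = 0$ for $j > 0$, and $\Hom_\V(C,D)$ consists
of the maps $N(C) \to N(D)$ commuting with $\theta$. This vanishing and the above
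filtrations are the two conditions which characterize the heart of a bounded
t-structure~\cite[Lemma 3.2]{Br}. Moreover, the functor in (1) is fully faithful.

To see that it is dense, take $(N,a) \in \Aut\B$. A distinguished triangle
$D = (u,v,w)$ on a presentation $v$ of $N$ is pure, and $N(D) = N$. View $a$ as
an automorphism of $M(D)$, and factor $h_w$ as $\iota\pi$ through $M(D)$.
Replacing $w$ by $\iota a\pi$ gives a pure triangle $D_a$. Choose an endomorphism
$b$ of the triangle $D$ inducing $a^{-1}$ on $M(D)$. The identity in degrees
$-1,0$ and $b$ in degrees $1,2,3$ extend to a chain map $e\colon D_a \to D$. On
$M(D)$, the map $e$ induces $1$ and $\Phi(e)$ induces $a^{-1}$. Hence
$\theta_{D_a} = a$, which proves (1).

\smallskip

For (2), let $C$ be unipotent. After a shift we have a truncation triangle
$C' \to C \overset{p}\to P \to C'[1]$ with $P$ pure and $C' \in \V^{\le-1}$. For
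large $r$ we have $(\theta_P-1)^rp = p(\theta_C-1)^r = 0$ in $\Sc$. Since
$\Hom_\Sc(C'[1],P) = 0$ by~\eqref{eq:vanish}, the triangle $P$ is unipotent, and
then so is $C'$. By induction, all cohomology objects of $C$ are unipotent pairs.
A unipotent pair is an iterated extension of pairs $(N,1)$, and these are
represented by distinguished triangles. So $C \in \U$, and (2) follows.

Finally, $g(C)$ is a bounded complex for every triangle $C$, and $g$ preserves
cones and homotopies. If $C$ is pure, then $g(C^i) = 0$ for $i > 0$, while the
$\tau^{\le0}C^i$ with $i \le 0$ resolve $N(C)$. By Lemma~\ref{lem:G}(2), $g(C)$
is a resolution of $N(C)$. This gives (3).
\end{proof}

Now we compute the K-theory of objects and of split triangles. Let $\Pc$ be the
additive category of split triangles. As $\T$ has a bounded t-structure, it is
idempotent complete~\cite{LC}, so these are exactly the triangles which vanish in
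$\V$. We write $\Ch$ and $\Ac$ for the categories of bounded complexes and of
bounded exact complexes, with the degreewise exact structure. The chains of
subcategories in the following proof are rejective in the sense of
Iyama~\cite{I}.

\begin{lem} \label{lem:additive}
The functors $X \mapsto (g\Sigma^mX)_{m \in \mathbb Z}$ and $C \mapsto g(C)$
induce equivalences
$$ K^\oplus(\T) \to K(\Gr\G) \qquad \text{and} \qquad K(\Pc) \to K(\Ac\G). $$
\end{lem}

\begin{proof}
Suppose that an additive category $\X$ is the union of an increasing chain of
full additive subcategories $\X_m$, $m \in \mathbb Z$, whose inclusions have
right adjoints $t_m$. Suppose that $t_{m-1}X \to X$ is a monomorphism in $\X_m$
for $X \in \X_m$, and that each object is killed by $t_m$ for $m \ll 0$. Put
$\bar\X_m = \X_m/[\X_{m-1}]$. We claim that the $t_m$ induce an equivalence
$$ K(\X) \longrightarrow \bigoplus_m K(\bar\X_m). $$

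The inclusion $\Kb(\X_{m-1}) \subseteq \Kb(\X_m)$ has the right adjoint
$t_{m-1}$, whose kernel is generated by the complexes
$\tilde X = (t_{m-1}X \to X)$ in degrees $-1,0$. The group
$\Hom(\tilde X,\tilde Y[i]) = \Hom(X,\tilde Y[i])$ is $\Hom_{\bar\X_m}(X,Y)$ for
$i = 0$ and vanishes otherwise. So this kernel projects equivalently onto
$\Kb(\bar\X_m)$, and $K(\X_m) \simeq K(\X_{m-1}) \oplus K(\bar\X_m)$. Hence for
each $a$ we have
$$ K(\X) \simeq K(\X_a) \oplus \bigoplus_{m>a} K(\bar\X_m). $$
Each class in $K_q(\X)$ comes from an additive subcategory generated by finitely
many objects, so $t_a$ kills it for $a \ll 0$. The claim follows.

For the first equivalence take $\X_m = \T^{\le m}$ and apply
Lemma~\ref{lem:G}(2). For the second take $\X_m = \Pc \cap \W[-m]$. If $B^i$
denotes the image of $d^{i-1}$ in a split triangle, then $\X_m$ is defined by
$B^{m-2},B^{m-1},B^m \in \T^{\le0}$. The truncation $C \mapsto C'$ replaces $B^0$
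by $\tau^{\le-1}B^0$. So it preserves split triangles, and the hypotheses hold
by~\eqref{eq:corefl}. The functor $B^m$ identifies $\bar\X_m$ with
$\T^{\le0}/[\T^{\le-1}]$, and $gB^m(t_mC) = gB^m(C)$ is the object of $m$-cycles
of $g(C)$. By additivity the cycle functors identify $K(\Ac\G)$ with
$\bigoplus_m K(\G)$, so Lemma~\ref{lem:G}(2) applies again.
\end{proof}

The last ingredient shows that simplices of dimension at most two determine the
spaces we are studying. Let $\M$ be an abelian category with an automorphism. By
a \emph{spectral system} we mean a simplicial family of strictly full additive
subcategories $E_n \subseteq \Sp_n\M$ closed under extensions and under kernels
of epimorphisms. Each $E_n$ is an exact category. Examples are $G_\bullet$,
Waldhausen's $S_\bullet\A \subseteq G_\bullet$, and, inside $\Sp_\bullet(\mo\T)$,
the families $\U_\bullet$ and $\V_\bullet$. In the last two, the exact sequences
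are those which split at each $(i,j)$.

The homotopy in (1) below is adapted from Grayson's proof of the additivity
theorem~\cite{G}. The cube in (2) is of the kind used in Dyckerhoff's
categorified Dold--Kan correspondence~\cite{D}.

\begin{prop} \label{prop:dim2}
Let $E_\bullet$ be a spectral system.
\begin{enumerate}
\item There is a natural equivalence
$|E_\bullet^\simeq| \simeq \Omega^\infty|K(E_\bullet)|$.
\item For $n \ge 3$ and all $q$, the group $K_q(E_n)$ is generated by degenerate
elements.
\item Let $E_\bullet \to E'_\bullet$ be a simplicial exact functor of spectral
systems, such that $K(E_1) \to K(E'_1)$ is an equivalence and $|K(E'_\bullet)|$
is contractible. Then $\Omega|K(E_\bullet)|$ is naturally the cofibre of
$K(E_2) \to K(E'_2)$.
\end{enumerate}
\end{prop}

\begin{proof}
Note that monotone maps $\alpha \le \beta\colon [p] \to [n]$ induce a natural
morphism of spectral objects $\alpha^*X \to \beta^*X$.

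(1) Fix $m$ and put $F_n = S_mE_n$, with the pointwise exact structure. Let $Y_n$
be the groupoid of short exact sequences $X' \to X \to X''$ in $F_n$. We claim
that the maps $|Y_\bullet| \to |F_\bullet^\simeq|$ given by $X$ and by
$X' \oplus X''$ are homotopic.

Put $Y'_n = Y_{2n+1}$, where $[2n+1] = [1] \times [n]$ is ordered
lexicographically. For a monotone $\epsilon\colon [n] \to [1]$, let
$\beta_\epsilon(i) = (\epsilon(i),i)$. The $\beta_\epsilon^*$ form a simplicial
homotopy between $\beta_0^*,\beta_1^*\colon Y'_\bullet \to Y_\bullet$. The map
$\beta_0^*$ is an equivalence on realizations, because $q \mapsto Y_{p+1+q}$ is
augmented over $Y_p$ with an extra degeneracy. Since $\beta_0 \le \beta_\epsilon$,
we can form in $F_n$ the push-out
$$ \beta_\epsilon^*X' \sqcup_{\beta_0^*X'} \beta_0^*X. $$
It commutes with simplicial operators up to canonical isomorphism, so it defines
a homotopy of maps $|Y'_\bullet| \to |F_\bullet^\simeq|$. For $\epsilon = 0$ it
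is $\beta_0^*X$. The map $\beta_0^*X' \to \beta_1^*X'$ factors at $(i,j)$ through
$X'(\beta_0j,\beta_0j) = 0$, so for $\epsilon = 1$ we get
$\beta_1^*X' \oplus \beta_0^*X''$. This proves the claim.

A flag $X_1 \subseteq \dots \subseteq X_m$ in $E_n$ is naturally filtered in
$S_mE_n$ by the flags $(X_{\min(a,b)})_a$, $0 \le b \le m$. The factors are the
flags with a single jump, equal to $X_b/X_{b-1}$. By the claim, the successive
quotients give an equivalence
$|(S_mE_\bullet)^\simeq| \to |E_\bullet^\simeq|^m$, with inverse given by direct
sums. As $|E_\bullet^\simeq|$ is connected, Segal's delooping criterion yields
$|E_\bullet^\simeq| \simeq \Omega|(S_\bullet E_\bullet)^\simeq|$. Realizing first
in the $S$-direction identifies this space with $\Omega^\infty|K(E_\bullet)|$.

(2) For $J \subseteq \{1,\dots,n\}$ define a monotone $\alpha_J\colon [n] \to [n]$
by $\alpha_J(i) = i-1$ for $i \in J$ and $\alpha_J(i) = i$ otherwise. The objects
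$\alpha_J^*X$ form a commutative cube, with total complex
$$ 0 \to \alpha_{\{1,\dots,n\}}^*X \to \dots \to
\bigoplus_{l=1}^n \alpha_{\{l\}}^*X \to X \to 0. $$
Given $(i,j)$, choose $l \in \{1,\dots,n\} \setminus \{i,j\}$, which is possible
as $n \ge 3$. At $(i,j)$ the edges of the cube in direction $l$ are identities.
So the complex is exact, and its cycles lie in $E_n$ by closure under kernels of
epimorphisms. Additivity gives $\sum_J (-1)^{|J|}\alpha_J^* = 0$ on $K_q(E_n)$.
Now $\alpha_\emptyset$ is the identity and no other $\alpha_J$ is injective.

(3) Let $Q_n$ be the cofibre of $K(E_n) \to K(E'_n)$. Then $Q_0$ and $Q_1$
vanish. By (2) and the exactness of normalization, the normalized complexes of
$\pi_qQ_\bullet$ vanish above degree two. The skeletal filtration thus gives
$|Q_\bullet| \simeq S^2 \wedge Q_2$. On the other hand,
$|Q_\bullet| \simeq S^1 \wedge |K(E_\bullet)|$.
\end{proof}

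\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) The second assertion is Proposition~\ref{prop:tstr}(2), and virtual triangles
are clearly acyclic. Conversely, let $(u,v,w)$ be acyclic and let
$X \overset{u}\to Y \overset{v_0}\to Z_0 \to \Sigma X$ be distinguished. Both
$h_Z$ and $h_{Z_0}$ are extensions of $\ker h_{\Sigma u}$ by $\Coker h_u$. So
they have the same class in $K_0(\mo\T^{\le m})$, which is the split
Grothendieck group of $\T^{\le m}$ by Lemma~\ref{lem:G}(1). Taking $m$ large, we
find $Q$ with $Z \oplus Q \cong Z_0 \oplus Q$. Put $R = Z_0 \oplus Q$.

By acyclicity, $v$ and $v_0$ factor through each other. Hence elementary
automorphisms of $Z \oplus Z_0$ carry $(v,0)$ to $(v,v_0)$ and then to $(0,v_0)$.
It follows that $(v,0)\colon Y \to Z \oplus R$ is isomorphic under $Y$ to
$(v_0,0)\colon Y \to Z_0 \oplus R$. So after adding the split triangle
$\Sigma^{-1}R \to 0 \to R = R$, the third map can be replaced so as to give a
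distinguished triangle. This property survives adding further split triangles.
Applying the same argument to the two rotations shows that $(u,v,w)$ is virtual.

\smallskip

(2) and (3). We first recall why $K(\A) \to \Kg$ is an equivalence, since
Proposition~\ref{prop:dim2} gives a short proof of this theorem of Neeman. The
normalized complex of $K_q(S_\bullet\A)$ is $K_q(\A)$ in degree one. We have
$G_1 = \Gr\A$ and $G_2 = \Ac\A$. By additivity, the non-degenerate part of
$K_q(G_2)$ is given by the triangles $X \to 0 \to \Sigma X = \Sigma X$. So the
normalized complex of $K_q(G_\bullet)$ is
$$ K_q(\A)[t^{\pm1}] \xrightarrow{\,1+t\,} K_q(\A)[t^{\pm1}] $$
in degrees two and one. The inclusion is therefore a quasi-isomorphism.

Now let $\C$ be $\U$ or $\V$, and let $\Ht$ be its heart from
Proposition~\ref{prop:tstr}. By (1) and Proposition~\ref{prop:dim2}(1), the
spectrum $\Omega|K(\C_\bullet)|$ represents $\Ku$ or $\Kv$, respectively. It
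remains to find the fibre of its map to $\Omega|K(G_\bullet)|$. Consider the
square of spectral systems
$$
\begin{CD}
\C_\bullet @>{g}>> \Sp_\bullet(\Gr\G) \\
@V{H^*}VV          @VV{H}V            \\
G_\bullet  @>>>    \Sp_\bullet(\Gr\A).
\end{CD}
$$
Both rows are K-equivalences in degree one, by Lemma~\ref{lem:additive}. We have
$\Sp_2(\Gr\G) = \Ch\G$, and additivity for the brutal filtration shows that the
three faces give $K(\Ch\G) \simeq K(\Gr\G)^3$. The same holds for $\A$. Together
with Proposition~\ref{prop:dim2}(2), this shows that the normalized complexes of
the right column are exact, so its realizations are contractible. By
Proposition~\ref{prop:dim2}(3), our map is the one between the cofibres of the
rows of the left square below:
$$
\begin{CD}
K(\C_2)  @>>> K(\Ch\G) \\
@VVV          @VVV     \\
K(\Ac\A) @>>> K(\Ch\A)
\end{CD}
\qquad\qquad
\begin{CD}
K(\C) @>>> K(\Db\G)  \\
@VVV       @VVV      \\
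K(0)  @>>> K(\Db\A).
\end{CD}
$$
Here $K(\C)$ refers to the stable $\infty$-category obtained by inverting the
homotopy equivalences in $\C_2$.

Waldhausen's fibration theorem~\cite[1.6.4]{W}, applied to the homotopy
equivalences in $\C_2$ and to the quasi-isomorphisms in the other three corners,
maps the left square to the right one. The fibres of this map are
$K(\Pc) \to K(\Ac\G)$ in the upper row and the identity of $K(\Ac\A)$ in the
lower row. Both are equivalences, the first by Lemma~\ref{lem:additive}. So the
rows of the two squares have the same cofibres.

By Proposition~\ref{prop:tstr} and Barwick's theorem, the right square is
equivalent to the one induced by the abelian categories
$$
\begin{CD}
\Ht @>>> \G      \\
@VVV     @VV{H}V \\
0   @>>> \A.
\end{CD}
$$
The upper functor factors through $\B$. By Lemma~\ref{lem:G}(3) and localization,
$K(\A)$ is the cofibre of $K(\B) \to K(\G)$. We conclude that the fibre of
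$\Omega|K(\C_\bullet)| \to \Omega|K(G_\bullet)|$ is the cofibre of the forgetful
map $K(\Ht) \to K(\B)$.

This map has the section $N \mapsto (N,1)$. For $\C = \U$ the section is an
equivalence by d\'evissage, since a unipotent pair $(N,a)$ is filtered by the
kernels of the powers of $a-1$. This proves (2). For $\C = \V$ the $n$-th
homotopy group of the cofibre is $\widetilde K_{n-1}(\Aut\B)$. As $K(\A)$ splits
off $\Kv$, this proves (3).
\end{proof}

% -----------------------------------------------------------------------------
\section{An example}

Let $k$ be a field. An automorphism of a finite dimensional vector space is the
same as a $k[t^{\pm1}]$-module of finite length. By d\'evissage,
\begin{equation} \label{eq:aut}
\widetilde K_q(\Aut(\mo k)) \cong \bigoplus_{\mathfrak m \ne (t-1)}
K_q(k[t^{\pm1}]/\mathfrak m),
\end{equation}
where $\mathfrak m$ runs over the maximal ideals. Under a mild finiteness
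assumption, this is enough to decide when the extra summand in
Theorem~\ref{thm:main}(3) vanishes.

\begin{prop} \label{prop:fail}
Assume that $\T$ is $k$-linear and that $\A$ has finite dimensional Hom-spaces.
Then $K(\A) \to \Kv$ is an equivalence if and only if every distinguished
triangle of $\T$ is split. Otherwise $K_1({}^v\T)/K_1(\A)$ has infinite rank, and
for $k = \mathbb C$ so has $K_n({}^v\T)/K_n(\A)$ for every $n \ge 1$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:tstr}, all distinguished triangles are split if and only
if $\B = 0$, and then the extra summand vanishes. Otherwise choose $N \in \B$ and
$W \in \T^{\le0}$ with $N(W) \ne 0$. Each object of $\B$ is a quotient of some
$g(Z)$, and $g(Z)(W)$ embeds in $\Hom_\A(H^0W,H^0Z)$. So evaluation at $W$ is an
exact functor $\B \to \mo k$. Its composite with $V \mapsto V \otimes_k N$ is a
sum of $d = \dim N(W)$ copies of the identity. Hence multiplication by $d$ on the
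group~\eqref{eq:aut} factors through $\widetilde K_q(\Aut\B)$.

For $q = 0$ the group~\eqref{eq:aut} is free of infinite rank. For
$k = \mathbb C$ it has infinite rank for all $q$, because a symbol of $q$
algebraically independent numbers has infinite order in $K_q(\mathbb C)$.
\end{proof}

This covers the bounded derived categories of all non-semisimple finite
dimensional algebras and of all projective varieties of positive dimension. In
the smallest case everything can be made explicit.

\begin{expl} \label{expl:A2}
Let $\A$ be the category of finite dimensional representations of the quiver
$\bullet \to \bullet$ over $k$, and let $\T = \Db(\A)$. The three indecomposables
of $\A$ form a distinguished triangle
$$ S \overset{u}\longrightarrow P \overset{v}\longrightarrow S'
\overset{w}\longrightarrow \Sigma S, $$
where $S$ and $P$ are projective. Since $\A$ is hereditary, we have
$\T^{\le0}/[\T^{\le-1}] \simeq \A$ and $\G \simeq \mo\A$. The subcategory $\B$
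consists of the functors vanishing on $S$ and $P$, so $\B \simeq \mo k$.
Theorem~\ref{thm:main} gives
$$ K_n({}^u\T) \cong K_n(k)^2, \qquad
K_n({}^v\T) \cong K_n(k)^2 \oplus \bigoplus_{\mathfrak m \ne (t-1)}
K_{n-1}(k[t^{\pm1}]/\mathfrak m). $$
For $k = \mathbb F_2$, the group $K_1(\A)$ is trivial, whereas $K_1({}^v\T)$ is
free abelian of countably infinite rank.

The failure in degree one can also be seen by hand. Let
$\lambda \in k \setminus \{0,1\}$ and $\sigma_\lambda = (u,v,\lambda w)$. This
triangle is virtual, since multiplying any one of its maps by $\lambda^{-1}$
makes it distinguished. Its Toda bracket is $\{\lambda\}$. The $2$-simplices
$\sigma_\lambda$ and $\sigma_1$ have the same faces, so together they define a
class $x \in K_1({}^v\T)$. They also have the same cohomology sequence, so $x$
maps to zero in $K_1({}^{gr}\A)$.

On the other hand, the bounded homological functor $\Hom_\T(S',-)$ induces a map
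from $K_1({}^v\T)$ to $K_1({}^{gr}\mo k) \cong k^\times$. It sends
$\sigma_\lambda$ to a long exact sequence whose only non-zero map is
$$ k = \Hom_\A(S',S') \overset{\lambda}\longrightarrow \Ext^1_\A(S',S) = k. $$
So the image of $x$ is $\lambda^{\pm1} \ne 1$. Thus $x$ is non-zero, and it does
not come from $K_1(\A)$.
\end{expl}

% =============================================================================
\end{document}
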